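\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{condition}{Condition}[section]
\newcommand{\exampleqed}{\hfill$\triangle$}

\title{Mirror Maps for Constructing Nonconvex Chebyshev Sets\\ with Application to Farthest Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set is called Chebyshev if every point of the space has exactly one nearest point in it. In Euclidean space every such set is convex, and a problem going back to Klee (1961) asks whether the same holds in Hilbert space. Earlier work either proves convexity under an added compactness or continuity hypothesis, or gives counterexamples in incomplete inner product spaces. In this article, we show that the answer is negative: $\ell_2$ contains an open bounded convex set, as close to the unit ball as desired, whose complement is Chebyshev. We treat the unit normals of this set as latent variables of a Fenchel mirror map, and we design the generator so that every fiber meeting the unit ball has exactly one point on the unit sphere. The construction gives a nonconvex Chebyshev set in every infinite-dimensional Banach space that is reflexive and strictly convex, including $\ell_p$ and $L_p[0,1]$ for $1<p<\infty$. It also settles the farthest point problem in Hilbert space: there is a bounded set, not a singleton, in which every point of the space has exactly one farthest point.
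\end{abstract}

\section{Introduction}

Projection onto a constraint set is a basic step in approximation, optimization and least squares estimation. A subset $M$ of a real normed space $X$ is \emph{Chebyshev} if the projection is always well defined, that is, if every $x\in X$ has exactly one nearest point in $M$. Nonempty closed convex subsets of a Hilbert space are Chebyshev, and in finite dimension there are no others \citep{bunt,motzkin}. Whether there are others in an infinite-dimensional Hilbert space is the Chebyshev set problem \citep{klee}. The companion farthest point problem asks whether a set must be a singleton if every point of the space has exactly one farthest point in it. Accounts of these questions are given by \citet{bv}, \citet{borwein}, \citet{hu} and \citet{fm}. They record the Hilbert space case as open, and we know of no later solution.

Previous work follows two lines. The first adds a hypothesis and concludes convexity. A Chebyshev set in Hilbert space is convex if it is weakly closed \citep{klee}, if it is approximatively compact \citep{es}, or if its metric projection is continuous \citep{asplund,vlasov}. Asplund also showed that any counterexample would yield one whose complement is bounded and convex, which he called a Klee cavern. The second line gives up completeness. \citet{johnson} constructed a nonconvex Chebyshev set in the space of finitely supported sequences with the Euclidean norm; see also \citet{jiang} and \citet{bv}. There, each new coordinate supplies nearest points for the vectors supported on the earlier ones, and the induction does not reach vectors of infinite support.

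Our starting point is the mirror likelihood of \citet{hrd}, which was developed for statistical modeling of constrained data. They replace the Euclidean projection by the Fenchel mirror map of a generator $\psi$, and they study the map through its fibers, which are the subdifferentials of $\psi$. In their model for sparse correlation matrices, a nonsmooth term in the generator stretches fibers along intervals. The underlying convex analysis is classical. What we borrow is the idea of selecting the generator for the shape of its fibers. We show that a Klee cavern exists as soon as every fiber that meets a unit ball has exactly one point on the unit sphere.

Three difficulties stand in the way of such a generator. First, a kink along a hypersurface stretches only the fibers over that hypersurface, and an open region is left untreated. Second, if two kinks cross, the fiber becomes two-dimensional and may meet the sphere many times. Third, a segment that starts outside the ball may cross the sphere twice. We add kinks in infinitely many stages, each confined to the region left by the earlier ones. Near the boundary of that region the new kink moves to ever higher coordinates and fades out, so kinks never cross. Every segment is directed away from a point inside the ball, so it crosses the sphere at most once. Finally, a point that is never treated must have infinitely many coordinates bounded away from zero, or else lie off the open ball. The use of fresh coordinates recalls \citet{johnson}, and the use of a weaker norm to push a defect to infinity recalls \citet{bessaga}.

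The outcome is a nonconvex Chebyshev set in every infinite-dimensional, reflexive, strictly convex Banach space (Theorem~\ref{thm:chebyshev}), and a counterexample to the farthest point problem in every infinite-dimensional Hilbert space (Theorem~\ref{thm:farthest}). All proofs are in Section~\ref{sec:supp}.

\section{Methodology}

\subsection{Mirror map and its fibers}
\label{sec:mirror}

Let $V$ be an infinite-dimensional real Banach space with norm $\|\cdot\|$, closed unit ball $B$, unit sphere $S$, and a Schauder basis $(e_n)_{n\ge1}$ of unit vectors. The reader may keep $V=\ell_2$ in mind. We identify a vector with its sequence of coordinates and fix $b\ge1$ such that $|z_n|\le b\|z\|$ for all $n$ and all $z\in V$. For any sequence $y$, write $P_my=\sum_{n<m}y_ne_n$ and $Q_my=y-P_my$. For $z\in V$ we have $P_mz\to z$ and $z_m\to0$.

The mirror map will use a much weaker norm. Put $\eta_n=10^{-5n}b^{-2}$, so that $\sum_{m\ge k}\eta_m\le2\eta_k$. In Section~\ref{sec:cutoffs} we fix weights satisfying
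\begin{equation}\label{eq:weights}
s_0=1,\qquad 0<s_n\le\eta_ns_{n-1}\quad(n\ge1).
\end{equation}
Let $E$ be the Hilbert space of sequences with $\|y\|_E^2=\sum_{n\ge1}s_n^2y_n^2<\infty$. Its inner product is $\langle\cdot,\cdot\rangle$, and all gradients, Hessians and subdifferentials refer to this inner product. The maps $P_m$ and $Q_m$ are orthogonal projections in $E$. We have $V\subset E$ and
\begin{equation}\label{eq:embed}
\|Q_mz\|_E\le2bs_m\|z\|,\qquad \|z\|_E\le\|z\|/10\qquad(z\in V).
\end{equation}

Let $D$ be the closed unit ball of $E$ and $D^\circ$ its interior. We consider generators $\psi=h+\iota_D$, where $\iota_D$ is $0$ on $D$ and $+\infty$ elsewhere, $h:D\to\mathbb R$ is continuous, and $h-\frac14\|\cdot\|_E^2$ is convex. The mirror map and the conjugate are
\begin{equation}\label{eq:mirror}
T(z)=\arg\max_{w\in E}\{\langle z,w\rangle-\psi(w)\},\qquad
\psi^*(z)=\max_{w\in E}\{\langle z,w\rangle-\psi(w)\}.
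\end{equation}
The maximizer exists by weak compactness of $D$ and is unique by strict convexity. The definition of a subgradient gives $T(z)=y$ if and only if $z\in\partial\psi(y)$, as in \citet[Theorem~1]{hrd}. We restrict the latent variable $z$ to $B$, so the fiber over $y$ is
\[
\mathcal F_y=\{z\in B:T(z)=y\}=B\cap\partial\psi(y).
\]

\begin{condition}[Single crossing]\label{cond:single}
Every nonempty fiber $\mathcal F_y$ contains exactly one point of $S$.
\end{condition}

This condition converts an optimization problem over the sphere into one that always has a unique solution.

\begin{theorem}[Unique maximizer on the sphere]\label{thm:sphere}
Suppose $V$ is reflexive and Condition~\ref{cond:single} holds. For every $\xi\in V^*$, the function $\xi-\psi^*$ attains its supremum over $S$ at exactly one point.
\end{theorem}

A finite-dimensional example shows what one kink can achieve.

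\begin{example}[One kink]\label{ex:kink}
In $\mathbb R^d$ with a single Euclidean norm, take $\psi(y)=\frac12\|y\|^2+2(y_1)_+$, where $t_+=\max(t,0)$. If $y_1=0$, then $\partial\psi(y)=[y,y+2e_1]$, and this segment has exactly one unit vector whenever it meets the ball. If $y_1>0$, then $\partial\psi(y)=\{y+2e_1\}$ misses the ball. Thus the upper half of the ball is filled with fibers of the required kind. In the open lower half, every fiber is a single point and the condition fails.
\exampleqed
\end{example}

\subsection{Cutoff functions and weights}
\label{sec:cutoffs}

To treat the remaining region, we need cutoffs that disturb neither convexity nor the direction of the fibers. Call a continuous function $f$ on $D$ \emph{$\eta$-small} if it is $C^2$ on $D^\circ$ and, at every $y\in D^\circ$,
\[
\|\nabla^2f(y)\|_{\mathrm{op}}\le\eta,\qquad
\nabla f(y)=\theta y+r\quad\text{for some }\theta\in\mathbb R,\ r\in V\text{ with }|\theta|+\|r\|\le\eta .
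\]
Such a function is $\eta$-Lipschitz on $D$ for $\|\cdot\|_E$, and $\frac\eta2\|\cdot\|_E^2-f$ is convex. The constants $\eta$ add under sums and under uniformly convergent series.

\begin{lemma}[Small functions with prescribed support]\label{lem:support}
For every open $U\subseteq D^\circ$ and every $\epsilon>0$, there is a $1$-small function $\rho:D\to[0,\epsilon]$ with $\{\rho>0\}=U$.
\end{lemma}

We fix three further ingredients, none of which depends on the weights.
\begin{enumerate}
\item A sequence $(a_k)_{k\ge1}$ with $1/(4k)\le a_k\le1/4$ that takes each of the values $1/4,1/8,1/12,\dots$ infinitely often.
\item For $m\ge k$, a smooth function $\chi_{k,m}:P_mV\to[0,1]$ that equals $0$ where $\|p\|\le1-3a_k$ and equals $1$ where $\|p\|\ge1-2a_k$. The space $P_mV$ has finite dimension, so such a function exists.
\item A smooth function $\omega:\mathbb R\to[0,1]$ that equals $0$ on $[1,2]$ and equals $1$ outside $(3/4,3)$.
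\end{enumerate}

\begin{lemma}[Choice of weights]\label{lem:weights}
There are weights satisfying \eqref{eq:weights} such that, for every $m$, every $k\le m$ and every $1$-small $\rho$, the functions $s_m\,\chi_{k,m}\circ P_m$ and $s_m\,\omega(2^m\rho)$ are both $\eta_m$-small.
\end{lemma}

We use these weights from now on. We also set $C_k=100b^2/a_k$, and note that
\begin{equation}\label{eq:constants}
\sum_{k\ge1}C_k\eta_k\le\sum_{k\ge1}400k\,10^{-5k}<\frac1{200},\qquad
\eta_k\le\frac{a_k}{800b^2}.
\end{equation}

\subsection{Construction of the generator}
\label{sec:construction}

We define open sets $D^\circ=U_1\supseteq U_2\supseteq\cdots$ recursively; $U_k$ is the region still untreated before stage $k$. Given $U_k$, use Lemma~\ref{lem:support} to choose a $1$-small $\rho_k:D\to[0,2^{-k}]$ with $\{\rho_k>0\}=U_k$. For $y\in D$ and $m\ge k$, define
\begin{align}
\phi_{k,m}(y)&=s_m\|Q_my-a_ke_m\|_E-\tfrac12a_ks_m^2-c_{k,m}(y),\label{eq:phi}\\
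c_{k,m}(y)&=2s_m\bigl\{\chi_{k,m}(P_my)+\omega(2^m\rho_k(y))\bigr\},\notag\\
\delta_k(y)&=\sum_{m\ge k}s_{m+2}^2\bigl\{1-\omega(2^m\rho_k(y))\bigr\}.\notag
\end{align}
Then put
\begin{equation}\label{eq:g}
g_k=\Bigl\{\sum_{m\ge k}(\phi_{k,m})_+^2\Bigr\}^{1/2}-\delta_k,\qquad
U_{k+1}=\{y\in U_k:g_k(y)<0\}.
\end{equation}
Lemma~\ref{lem:stage} below shows that $g_k$ is continuous, so $U_{k+1}$ is open. The generator is
\begin{equation}\label{eq:generator}
\psi=h+\iota_D,\qquad h(y)=\tfrac12\|y\|_E^2+\sum_{k\ge1}C_k\,(g_k(y))_+ .
\end{equation}

\begin{remark}
The first term of \eqref{eq:phi} measures the distance from $y$ to the point $P_my+a_ke_m$, and its gradient points directly away from that point. The cutoff $\chi_{k,m}$ switches the term off unless that point lies well inside $B$. The cutoff $\omega$ selects one or two indices $m$, which tend to infinity as $y$ approaches the boundary of $U_k$. Subtracting $\delta_k$ from the root sum of squares merges the two selected terms into a single $C^1$ kink $\{y\in U_k:g_k(y)=0\}$.
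\end{remark}

\section{Fiber theory}

\subsection{Subdifferential of the generator}
\label{sec:subdiff}

We first verify that \eqref{eq:generator} is a generator in the sense of Section~\ref{sec:mirror}. Each stage is nonconvex, but only slightly, and it has no first-order effect outside the region that it treats.

\begin{lemma}[One stage]\label{lem:stage}
For every $k$ the following hold.
\begin{enumerate}
\item[(i)] On $D$, the function $g_k$ is $12\eta_k$-Lipschitz, $g_k\le4\eta_k$, and $g_k+5\eta_k\|\cdot\|_E^2$ is convex.
\item[(ii)] If $y\in D^\circ\setminus U_k$, then $(g_k(w))_+\le8\|w-y\|_E^2$ for all $w\in D$.
\item[(iii)] If $y\in U_k\setminus U_{k+1}$, then $g_k$ is $C^1$ near $y$.
\end{enumerate}
\end{lemma}

Summing over the stages, we find that at most one of them contributes to the subdifferential at any point.

\begin{lemma}[Subdifferentials]\label{lem:subdiff}
The function $h$ is continuous on $D$, and $h-\frac14\|\cdot\|_E^2$ is convex. For $z\in B$ we have $T(z)\in D^\circ$ and $|\psi^*(z)|\le1/50$. For $y\in D^\circ$,
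\[
\partial\psi(y)=
\begin{cases}
\{y\}, & y\in\bigcap_kU_k,\\[2pt]
[\,y,\ y+C_k\nabla g_k(y)\,], & y\in U_k,\ g_k(y)=0,\\[2pt]
\{y+C_k\nabla g_k(y)\}, & y\in U_k,\ g_k(y)>0,
\end{cases}
\]
and exactly one of these cases occurs.
\end{lemma}

\subsection{Position of the fibers relative to the sphere}
\label{sec:position}

It remains to locate these points and segments in the norm of $V$. The next lemma says that a segment which meets $B$ is long and is directed away from an interior point of $B$.

\begin{lemma}[Direction and length]\label{lem:direction}
Let $y\in U_k\setminus U_{k+1}$ and $d=\nabla g_k(y)$. Suppose $y+\lambda d\in B$ for some $\lambda\in[0,C_k]$. Then $y,d\in V$ and $C_k\|d\|>2$. Moreover, $d=\tau(y-v)$ for some $\tau>0$ and some $v\in V$ with $\|v\|<1$.
\end{lemma}

The following lemma removes the obstruction seen in Example~\ref{ex:kink}. It has no finite-dimensional counterpart.

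\begin{lemma}[Exhaustion]\label{lem:exhaust}
No $y\in V$ with $\|y\|<1$ belongs to every $U_k$.
\end{lemma}

Together these lemmas give the required shape of the fibers.

\begin{theorem}[Single crossing of the fibers]\label{thm:fibers}
The generator \eqref{eq:generator} satisfies Condition~\ref{cond:single}.
\end{theorem}

\section{Application to nearest and farthest points}
\label{sec:application}

We now let $V$ be a subspace of a dual space $X^*$, so that each $z\in S$ is a unit normal in $X$. For $\epsilon\in(0,1)$, define
\begin{equation}\label{eq:M}
f(x)=\sup_{z\in S}\{z(x)-\epsilon\psi^*(z)\},\qquad M=\{x\in X:f(x)\ge1\}.
\end{equation}
The set $M$ is a union of half-spaces indexed by $S$. By Theorems~\ref{thm:sphere} and~\ref{thm:fibers}, every point outside $M$ is strictly closer to one of these half-spaces than to each of the others.

\begin{theorem}[Nonconvex Chebyshev sets]\label{thm:chebyshev}
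Let $X$ be an infinite-dimensional real Banach space that is reflexive and strictly convex. Then $X$ contains a nonconvex Chebyshev set $M$ whose complement is open and convex. If $X$ has a Schauder basis, then for every $\epsilon\in(0,1)$ the set $M$ can be chosen so that
\[
\{x:\|x\|<1-\epsilon\}\subseteq X\setminus M\subseteq\{x:\|x\|<1+\epsilon\}.
\]
\end{theorem}

\begin{example}[Classical spaces]
For $1<p<\infty$, the spaces $\ell_p$ and $L_p[0,1]$ are reflexive and strictly convex and have bases, so each contains a Klee cavern. Combining the theorem with \citet{bunt} and \citet{motzkin}, all Chebyshev subsets of a real Hilbert space are convex if and only if the space has finite dimension.
\exampleqed
\end{example}

To pass to farthest points we invert in the unit sphere. This device is due to Ficken and was used by \citet{klee} and \citet{asplund}.

\begin{theorem}[Farthest points]\label{thm:farthest}
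Every infinite-dimensional real Hilbert space contains a closed bounded set $N$, not a singleton, such that every point of the space has exactly one farthest point in $N$. In $\ell_2$, the set $N$ can be chosen with nonempty interior.
\end{theorem}

\section{Discussion}

We have reduced the Chebyshev set problem to a condition on the fibers of a mirror map, and we have built a generator that meets it. Completeness causes no difficulty, because every vector of the open unit ball is treated at a finite stage, whether or not its support is finite. The example is consistent with the known sufficient conditions for convexity. The complement of a bounded set is weakly dense, and by \citet{asplund} the metric projection onto our set in $\ell_2$ must have discontinuities.

Two questions are left open. First, Theorem~\ref{thm:chebyshev} needs reflexivity and strict convexity, so we do not decide whether every infinite-dimensional Banach space contains a nonconvex Chebyshev set. The construction of the generator uses neither property; they enter only when we select a maximizing normal and a vector at which it attains its norm. Second, the inversion behind Theorem~\ref{thm:farthest} relies on the inner product, and the farthest point problem in $\ell_p$ for $p\neq2$ would need another argument.

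\clearpage
\section{Supplementary materials}
\label{sec:supp}

\subsection{Proofs}

\subsubsection*{Proofs for Section~\ref{sec:mirror}}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $y=T(z)$. Since $\psi-\frac14\|\cdot\|_E^2$ is convex and $y$ minimizes $\psi-\langle z,\cdot\rangle$,
\[
\psi(w)\ge\psi(y)+\langle z,w-y\rangle+\tfrac14\|w-y\|_E^2\qquad(w\in E).
\]
Inserting this into \eqref{eq:mirror} gives
\begin{equation}\label{eq:smooth}
0\le\psi^*(z+z')-\psi^*(z)-\langle z',y\rangle\le\|z'\|_E^2\qquad(z'\in V).
\end{equation}
In particular, $\psi^*$ is continuous and convex on $V$, hence weakly lower semicontinuous. As $B$ is weakly compact, the set $A$ of maximizers of $\xi-\psi^*$ over $B$ is nonempty and convex, and $\psi^*$ is affine on $A$. It suffices to show that $A\cap S$ is a single point.

Let $z,z'\in A$, and put $\bar z=(z+z')/2$ and $y=T(\bar z)$. Then
\[
2\psi^*(\bar z)=\{\langle z,y\rangle-\psi(y)\}+\{\langle z',y\rangle-\psi(y)\}
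\le\psi^*(z)+\psi^*(z')=2\psi^*(\bar z).
\]
Equality forces $T(z)=T(z')=y$. Thus $A$ lies in one fiber $\mathcal F_y$, and by Condition~\ref{cond:single} it has at most one point in $S$.

Take any $z\in A$. If $\|z\|=1$, we are done. Otherwise $z$ is an interior maximum, and \eqref{eq:smooth} gives $\xi=\langle\cdot,y\rangle$ on $V$. Then $\xi-\psi^*$ equals the constant $\psi(y)$ on $\mathcal F_y$. Hence $\mathcal F_y\subseteq A$, and Condition~\ref{cond:single} supplies a point of $A\cap S$.
\end{proof}

\subsubsection*{Proofs for Section~\ref{sec:cutoffs}}

\begin{proof}[Proof of Lemma~\ref{lem:support}]
If $U$ is empty, take $\rho=0$. Otherwise, since $E$ is separable and finitely supported sequences are dense, $U$ is a countable union of open balls with finitely supported centers $p_i$ and radii $R_i$. Fix a smooth $\beta:\mathbb R\to[0,1]$ that is positive exactly on $(-\infty,1)$, and let
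\[
f_i(y)=\beta\bigl(\|y-p_i\|_E^2/R_i^2\bigr).
\]
The Hessian of $f_i$ is bounded, and its gradient is a bounded scalar multiple of $y-p_i$, where $p_i\in V$. So $f_i$ is $K_i$-small for some finite $K_i$. Take $\rho=\sum_i\epsilon_if_i$, where the $\epsilon_i>0$ satisfy $\sum_i\epsilon_i\le\epsilon$ and $\sum_i\epsilon_iK_i\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Suppose $s_1,\dots,s_{m-1}$ have been chosen. For $k\le m$, the function $\chi_{k,m}$ is constant outside a compact set, so its first and second partial derivatives are bounded. We have
\[
\nabla(\chi_{k,m}\circ P_m)=\sum_{n<m}s_n^{-2}\,(\partial_n\chi_{k,m}\circ P_m)\,e_n\in V .
\]
The $V$-norm of this vector and the operator norm of the Hessian are bounded by a constant that depends only on $\chi_{k,m}$ and $s_1,\dots,s_{m-1}$.

If $\rho$ is $1$-small, then $\|\nabla\rho\|_E\le1$ on $D^\circ$. By the chain rule, $\omega(2^m\rho)$ is $4^m(\sup|\omega'|+\sup|\omega''|)$-small. Neither bound involves $s_n$ for $n\ge m$. Any sufficiently small $s_m\in(0,\eta_ms_{m-1}]$ therefore works.
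\end{proof}

\subsubsection*{Proofs for Section~\ref{sec:subdiff}}

When the stage $k$ is fixed, we drop it from $a$, $C$, $\rho$, $\delta$, $g$, $\phi_m$, $c_m$ and $\chi_m$. We write
\[
N_m(y)=\|Q_my-ae_m\|_E,\qquad \Phi=\Bigl\{\sum_{m\ge k}(\phi_m)_+^2\Bigr\}^{1/2},
\]
so that $g=\Phi-\delta$. Call $m$ \emph{active} at $y$ if $\phi_m(y)>0$. We record three facts.

\begin{enumerate}
\item[(F1)] On $D$ we have $N_m<2$. Hence $\phi_m\le2s_m$, and $\phi_m<0$ wherever one of its two cutoffs equals $1$. If $m$ is active at $y$, then
\[
N_m(y)>as_m/2,\qquad \|P_my\|<1-2a,\qquad 3/4<2^m\rho(y)<3 .
\]
The last condition holds for at most two integers $m$, and these are consecutive.

\item[(F2)] If $y\in U_k$, then $0<\rho(y)\le2^{-k}$, so some $m\ge k$ has $2^m\rho(y)\in[1,2]$. For this $m$ we have $\omega(2^m\rho(y))=0$. At most two terms of $\delta(y)$ are nonzero, and their indices are at least $m-1$. Thus $0<\delta(y)\le2s_{m+1}^2$.

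\item[(F3)] By Lemma~\ref{lem:weights}, $c_m$ is $4\eta_m$-small. Since $s_{m+2}^2\le s_m$, the $m$th term of $\delta$ is $\eta_m$-small, so $\delta$ is $2\eta_k$-small.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
(i) The function $N_m$ is convex and $1$-Lipschitz, and $s_m\le\eta_m$. By (F3), $\phi_m$ is $5\eta_m$-Lipschitz and $\phi_m+2\eta_m\|\cdot\|_E^2$ is convex. Now
\[
\Phi=\sup\Bigl\{\sum_{m\ge k}\nu_m\phi_m:\ \nu_m\ge0,\ \sum_m\nu_m^2\le1,\ \nu\text{ finitely supported}\Bigr\}.
\]
Every $\nu_m$ here is at most $1$, and $\sum_{m\ge k}\eta_m\le2\eta_k$. So $\Phi$ is $10\eta_k$-Lipschitz and $\Phi+4\eta_k\|\cdot\|_E^2$ is convex. Also $\Phi\le\sum_{m\ge k}2s_m\le4\eta_k$. The claims follow because $\delta$ is nonnegative and $2\eta_k$-small.

(ii) Here $\rho(y)=0$, so $\rho(w)\le\|w-y\|_E$. If $m$ is active at $w$, then (F1) gives $2^{-m}<\frac43\|w-y\|_E$, and so
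\[
\phi_m(w)\le2s_m\le2\cdot4^{-m}\le4\|w-y\|_E^2 .
\]
At most two indices are active, and $g_+\le\Phi$.

(iii) Near $y$, the function $\rho$ is bounded below by a positive constant, so only finitely many indices can be active. Each $\phi_m$ is $C^1$ near every point of $D^\circ$ where it is nonnegative, since $N_m>0$ there. Hence $\Phi^2$ is $C^1$ near $y$. Finally $g(y)\ge0$, so (F2) gives $\Phi(y)\ge\delta(y)>0$, and $\Phi$ itself is $C^1$ near $y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subdiff}]
Write $F_k=C_k(g_k)_+$. By Lemma~\ref{lem:stage}(i), $0\le F_k\le4C_k\eta_k$ and $F_k$ is $12C_k\eta_k$-Lipschitz. The function $F_k+5C_k\eta_k\|\cdot\|_E^2$ is a maximum of two convex functions, hence convex. By \eqref{eq:constants}, the series $\sum_kF_k$ converges uniformly, $h-\frac14\|\cdot\|_E^2$ is convex, and
\[
\tfrac12\|y\|_E^2\le h(y)\le\tfrac12\|y\|_E^2+\tfrac1{50}\qquad(y\in D).
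\]
Let $z\in B$, so that $\|z\|_E\le1/10$. Then $-1/50\le-h(0)\le\psi^*(z)\le\frac12\|z\|_E^2\le1/50$. If $\|w\|_E=1$, then $\langle z,w\rangle-h(w)\le-2/5<\psi^*(z)$. Hence $T(z)\in D^\circ$.

Now fix $y\in D^\circ$. Each $F_i$ has one-sided directional derivatives at $y$, being a difference of convex functions. The Lipschitz constants are summable, so dominated convergence gives
\[
h'(y;w)=\langle y,w\rangle+\sum_{i\ge1}F_i'(y;w)\qquad(w\in E).
\]
If $y\in U_{i+1}$, then $F_i$ vanishes near $y$. If $y\notin U_i$, then $F_i'(y;\cdot)=0$ by Lemma~\ref{lem:stage}(ii). So all terms vanish when $y\in\bigcap_iU_i$.

Otherwise there is a unique $k$ with $y\in U_k\setminus U_{k+1}$, and only $F_k$ contributes. Put $d=\nabla g_k(y)$, which exists by Lemma~\ref{lem:stage}(iii). Then $F_k'(y;w)$ equals $C_k\langle d,w\rangle_+$ if $g_k(y)=0$, and equals $C_k\langle d,w\rangle$ if $g_k(y)>0$.

In each case $h'(y;\cdot)$ is the support function of the stated set. As $h$ is convex and $y$ is interior to $D$, that set is $\partial\psi(y)$.
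\end{proof}

\subsubsection*{Proofs for Section~\ref{sec:position}}

\begin{proof}[Proof of Lemma~\ref{lem:direction}]
\emph{Step 1: the form of the gradient.} Put $\nu_m=(\phi_m(y))_+/\Phi(y)$. Then $\sum_m\nu_m^2=1$, and hence $\sum_m\nu_m\ge1$. For active $m$, put
\[
t_m=s_m/N_m(y),\qquad v_m=P_my+ae_m .
\]
By (F1), $t_m<2/a$ and $\|v_m\|<1-a$. The gradient of $s_mN_m$ at $y$ is $t_m(Q_my-ae_m)=t_m(y-v_m)$. With sums running over the active indices, define
\[
d^0=\sum_m\nu_mt_m(y-v_m)=t(y-\bar v),\qquad t=\sum_m\nu_mt_m>0 .
\]
Here $\bar v$ is a convex combination of the $v_m$, so $\|\bar v\|\le1-a$. The remaining part of $d$ is $-\sum_m\nu_m\nabla c_m(y)-\nabla\delta(y)$. By (F3),
\begin{equation}\label{eq:d}
d=t(y-\bar v)+\theta y+r,\qquad r\in V,\quad |\theta|+\|r\|\le10\eta_k .
\end{equation}

\emph{Step 2: a first bound on $y$.} Let $z=y+\lambda d\in B$. By \eqref{eq:d},
\[
(1+\lambda t+\lambda\theta)\,y=z+\lambda t\bar v-\lambda r .
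\]
By \eqref{eq:constants}, $\lambda(|\theta|+\|r\|)\le10C\eta_k\le1/20$. Therefore $y\in V$ and
\[
\|y\|\le\frac{1+\lambda t+1/20}{1+\lambda t-1/20}\le2 .
\]
It follows from \eqref{eq:d} that $d\in V$.

\emph{Step 3: the direction.} By \eqref{eq:embed}, $N_m(y)\le4bs_m+as_m\le5bs_m$. So $t_m\ge1/(5b)$ for active $m$, and $t\ge1/(5b)$. By \eqref{eq:constants}, $20\eta_k<ta$. Put $\tau=t+\theta>0$ and $v=(t\bar v-r)/\tau$. Then $d=\tau(y-v)$, and
\[
\|v\|\le\frac{t(1-a)+10\eta_k}{t-10\eta_k}<1 .
\]

\emph{Step 4: the length.} Let $m$ be active. By \eqref{eq:weights}, \eqref{eq:embed}, \eqref{eq:constants} and (F1),
\[
\|Q_{m+1}y\|_E\le4bs_{m+1}\le4b\eta_ks_m\le as_m/4\le N_m(y)/2 .
\]
Hence $s_m|y_m-a|\ge N_m(y)/2$, that is, $t_m|y_m-a|\ge1/2$.

Let $n$ be the smallest active index. The only other possible active index is $n+1$. Read off coordinates $n$ and $n+1$ of $d^0$, using $t_n<2/a$ and $|y_{n+1}|\le2b$:
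\[
b\|d^0\|\ge|d^0_n|\ge\frac{\nu_n}2,\qquad
b\|d^0\|\ge|d^0_{n+1}|\ge\frac{\nu_{n+1}}2-\frac{4b}a\,\nu_n .
\]
These inequalities give
\[
1\le\nu_n+\nu_{n+1}\le\Bigl(4+\frac{16b}a\Bigr)b\|d^0\|\le\frac{20b^2}a\|d^0\| .
\]
By \eqref{eq:d} and \eqref{eq:constants}, $\|d\|\ge a/(20b^2)-20\eta_k\ge a/(40b^2)$. Thus $C\|d\|\ge5/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exhaust}]
Suppose that $y\in V$ has $\|y\|<1$ and lies in every $U_k$. Choose $a\in\{1/4,1/8,1/12,\dots\}$ with $\|y\|<1-3a$. Since $P_my\to y$ in $V$ and $y_m\to0$, there is $m_0$ such that
\[
\|P_my\|\le1-3a\quad\text{and}\quad|y_m|\le a/4\qquad\text{for all }m\ge m_0 .
\]
Choose $k\ge m_0$ with $a_k=a$, and let $m\ge k$ be the index given by (F2). Both cutoffs in $c_{k,m}(y)$ vanish, and $N_m(y)\ge s_m|y_m-a|\ge\frac34as_m$. Therefore
\[
g_k(y)\ge\phi_{k,m}(y)-\delta_k(y)\ge\tfrac14as_m^2-2s_{m+1}^2>0,
\]
where the last step uses $s_{m+1}\le\eta_ks_m$ and \eqref{eq:constants}. This contradicts $y\in U_{k+1}$.
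\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
Let $z\in\mathcal F_y$. By Lemma~\ref{lem:subdiff}, $y\in D^\circ$. If $y$ lies in every $U_k$, then $\partial\psi(y)=\{y\}$, so $y=z\in B$ and $\mathcal F_y=\{y\}$. Lemma~\ref{lem:exhaust} then gives $\|y\|=1$, as required.

Otherwise $y\in U_k\setminus U_{k+1}$ for some $k$. With $d=\nabla g_k(y)$, we have $z=y+\lambda d$ for some $\lambda\in[0,C_k]$. Take $\tau$ and $v$ from Lemma~\ref{lem:direction}, and note that $y\neq v$ because $d\ne0$.

The function $\sigma\mapsto\|v+\sigma(y-v)\|$ is convex and unbounded on $[0,\infty)$, and is less than $1$ at $\sigma=0$. So it equals $1$ at exactly one point $\sigma_0$, is less than $1$ before $\sigma_0$, and exceeds $1$ after it. For $\lambda'\ge0$, the point $y+\lambda'd$ corresponds to $\sigma=1+\lambda'\tau$. Since $z\in B$, we get $\sigma_0\ge1$, and so $\|y\|\le1$. Consequently
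\[
\|y+C_kd\|\ge C_k\|d\|-1>1 .
\]
Thus $\partial\psi(y)$, which contains $z$, is not $\{y+C_kd\}$. By Lemma~\ref{lem:subdiff} it is the segment $[y,y+C_kd]$. This segment corresponds to an interval of values of $\sigma$ that contains $\sigma_0$, so it has exactly one point in $S$.
\end{proof}

\subsubsection*{Proofs for Section~\ref{sec:application}}

\begin{proof}[Proof of Theorem~\ref{thm:chebyshev}]
We use two standard facts \citep[Sections 1.a and 1.b]{lt}. Every infinite-dimensional Banach space has a closed infinite-dimensional subspace with a Schauder basis. If a reflexive space has a Schauder basis, then so does its dual.

Let $V\subseteq X^*$ be a closed infinite-dimensional subspace with a basis, and take $V=X^*$ if $X$ has a basis. Then $V$ is reflexive. Let $\psi$ be the generator \eqref{eq:generator}, and define $f$ and $M$ by \eqref{eq:M}. The function $f$ is convex and $1$-Lipschitz, so $X\setminus M$ is open and convex. For $x\in X$, apply Theorems~\ref{thm:sphere} and~\ref{thm:fibers} to the functional $\xi(z)=z(x)/\epsilon$. They show that the supremum defining $f(x)$ is attained at exactly one point $z_x\in S$.

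A point of $M$ is its own unique nearest point. Let $x\notin M$, and put $R=1-f(x)>0$. For every $w\in M$,
\[
1\le f(w)=\{z_w(x)-\epsilon\psi^*(z_w)\}+z_w(w-x)\le f(x)+\|w-x\| .
\]
So $\|w-x\|\ge R$. If equality holds, then $z_w=z_x$ and $z_x(w-x)=R$.

By reflexivity and strict convexity, there is exactly one unit vector $u\in X$ with $z_x(u)=1$. Hence $x+Ru$ is the only possible point of $M$ at distance $R$ from $x$. It does belong to $M$, because
\[
f(x+Ru)\ge z_x(x)-\epsilon\psi^*(z_x)+R=1 .
\]
Thus $M$ is Chebyshev.

By Lemma~\ref{lem:subdiff},
\[
\Bigl|f(x)-\sup_{z\in S}z(x)\Bigr|\le\epsilon/50\qquad(x\in X).
\]
Therefore $0\notin M$, while $2u$ and $-2u$ lie in $M$ for any unit vector $u$ at which some $z\in S$ attains its norm. So $M$ is not convex. If $V=X^*$, the supremum in the display equals $\|x\|$, which gives the stated inclusions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:farthest}]
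First work in $\ell_2$, with inner product $(\cdot,\cdot)$. Take $M$ from Theorem~\ref{thm:chebyshev} with $\epsilon=1/2$, and put
\[
N=\{0\}\cup\{w/\|w\|^2:w\in M\}.
\]
This set is closed, lies in the closed ball of radius $2$ about the origin, and contains the closed ball of radius $2/3$.

Fix $x\in\ell_2$, and let $R=\sup_{p\in N}\|p-x\|$. Then $R>\|x\|$, so $\kappa=R^2-\|x\|^2$ is positive and $0$ is not a farthest point. Put $x'=-x/\kappa$. For $w\in M$, expanding the squares gives
\[
R^2-\Bigl\|\frac w{\|w\|^2}-x\Bigr\|^2
=\kappa+\frac{2(x,w)-1}{\|w\|^2}
=\frac\kappa{\|w\|^2}\Bigl\{\|w-x'\|^2-\frac{R^2}{\kappa^2}\Bigr\}.
\]
The left side is nonnegative and has infimum $0$ over $w\in M$. It tends to $\kappa$ as $\|w\|\to\infty$, so minimizing sequences are bounded. It follows that the distance from $x'$ to $M$ is exactly $R/\kappa$. The identity now shows that $w/\|w\|^2$ is a farthest point from $x$ in $N$ if and only if $w$ is a nearest point to $x'$ in $M$. There is exactly one such $w$.

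In a general infinite-dimensional Hilbert space, place $N$ in a closed subspace isometric to $\ell_2$, with orthogonal projection $\Pi$. For $p\in N$ we have $\|p-x\|^2=\|p-\Pi x\|^2+\|x-\Pi x\|^2$, so $x$ and $\Pi x$ have the same farthest points in $N$.
\end{proof}

\end{document}
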